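\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[Mixing Jacobi Matrices]{Localization and Poisson Statistics for Mixing Jacobi Matrices}
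\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\sloppy
\maketitle

\begin{abstract}
We determine the scaling limit of the eigenvalues of Jacobi matrices whose entries are a H\"older function of a $\psi$-mixing process. We show that positivity of the Lyapunov exponent, with no further input, implies Anderson localization. We then show that it implies convergence of the unfolded eigenvalues to a Poisson process at almost every energy with respect to the density of states. No regularity of the distribution of the entries or of the density of states is assumed. The results apply, at every nonzero coupling, to the Anderson--Bernoulli model and to H\"older potentials generated by the doubling map or the cat map.
\end{abstract}

\section{Introduction}

When the spectrum of a large Jacobi matrix is magnified until neighboring eigenvalues are a unit distance apart, most features of the matrix are expected to disappear. Two limiting patterns are basic. Equally spaced points accompany absolutely continuous spectrum, and the Poisson process is expected to accompany localization caused by disorder. The first half of this picture is now a general theorem. The second half has been proved under regularity assumptions which fail for some of the simplest random models, and which are not available for models generated by deterministic dynamics. This paper removes those assumptions for mixing coefficients.

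\smallskip

Let $\mu$ be a probability measure on $\R$ with compact infinite support, and let $p_0,p_1,\dots$ be its orthonormal polynomials. Their recurrence coefficients form the Jacobi matrix
\[
J=\begin{pmatrix} b_1&a_1&&\\ a_1&b_2&a_2&\\ &a_2&b_3&\ddots\\ &&\ddots&\ddots\end{pmatrix},
\]
and $\mu$ is the spectral measure of $J$ and $\delta_1$. The zeros $E_1^{(n)}<\dots<E_n^{(n)}$ of $p_n$ are the eigenvalues of the upper left $n\times n$ corner $J^{(n)}$. Their behavior near a point $E_0$ is tied to that of the Christoffel--Darboux kernel $K_n(x,y)=\sum_{j<n}p_j(x)p_j(y)$. \emph{Bulk universality} is the statement
\begin{equation}\label{eq:sine}
\frac{K_n(E_0+s/n,E_0+t/n)}{K_n(E_0,E_0)}\longrightarrow\frac{\sin\pi\rho(E_0)(s-t)}{\pi\rho(E_0)(s-t)},
\end{equation}
where $\rho$ is the density of states. It implies \emph{clock behavior}: the points $n(E_j^{(n)}-E_0)$ become equally spaced, with spacing $1/\rho(E_0)$.

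Lubinsky \cite{Lub} proved \eqref{eq:sine} under weak conditions on $\mu$. Breuer \cite{Breuer} showed that, at a strong Lebesgue point, it amounts to the convergence of the rescaled matrices $J^{(n)}$ to a canonical system with constant coefficients. Canonical systems then led to purely local criteria, with the scale adapted to the measure \cite{ELS,ELW}, and to further limits \cite{EKLY,ELY}. For ergodic Jacobi matrices, Avila, Last and Simon \cite{ALS} proved \eqref{eq:sine} at almost every point of the absolutely continuous spectrum. By Kotani's theory this means Lebesgue almost every point where the Lyapunov exponent $\gamma$ vanishes.

This leaves the set $\{\gamma>0\}$. There the answer must depend on the underlying dynamics, since even point spectrum can be absent \cite{AS}. For disordered or chaotic coefficients one expects localization and Poisson statistics.

Poisson statistics were first proved by Molchanov \cite{Mol} for a continuum model, and by Minami \cite{Min} for independent potentials with a bounded density. Germinet and Klopp \cite{GK} treated unfolded eigenvalues and the distribution of spacings. Bourgain \cite{Bour} reached H\"older continuous single site distributions, as well as Bernoulli distributions with certain small algebraic couplings; see also \cite{Klopp,HN}. These arguments use quantitative regularity of the single site distribution or of the density of states. For a Bernoulli potential with large coupling the density of states is singular \cite{CKM}.

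For potentials generated by chaotic dynamics, localization itself has been known only in part. The model problem is $b_n=\lambda F(2^n\omega)$. Positivity of $\gamma$ at small $\lambda$ goes back to Chulaevsky and Spencer \cite{CS}, and localization in that regime to Bourgain and Schlag \cite{BS}. Avila, Damanik and Zhang \cite{ADZ1} proved that $\gamma>0$ off a discrete set for general hyperbolic dynamics and all $\lambda\ne0$. They obtained localization when the sampling function is small or locally constant \cite{ADZ2}, because those are the cases in which they have uniform large deviation estimates. A related Jacobi model is studied in \cite{LWZ}. Uniform large deviation estimates also underlie the short proofs of localization for independent potentials \cite{B7,GKl,JZ}.

Our first result is that, for $\psi$-mixing H\"older coefficients, no such estimate is needed: $\gamma>0$ implies localization. Our second result is the counterpart of the theorem of \cite{ALS} on the set $\{\gamma>0\}$: the scaling limit of the eigenvalues is the Poisson process. As far as we know, these are the first proofs of localization for the doubling map and the cat map with arbitrary H\"older sampling function and coupling, and of Poisson statistics for those models and for the Anderson--Bernoulli model with arbitrary coupling.

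Section 2 contains the statements and an outline of the method. Section 3 collects the estimates at a fixed energy, and Section 4 proves the theorems. Section 5 gives the examples. The standard facts we use are stated in the appendix.

\section{Statement of Main Results}

Let $\xi=(\xi_j)_{j\in\Z}$ be a stationary sequence with values in a standard Borel space, and let $\tau$ be the shift. For $\Lambda\subset\Z$, let $\cF_\Lambda$ be the $\sigma$-algebra generated by $\xi_j$, $j\in\Lambda$. We take
\[
(a_n,b_n)=f(\tau^n\xi),\qquad n\in\Z,
\]
where $f$ takes values in $[C_0^{-1},C_0]\times[-C_0,C_0]$ for some $C_0\ge1$.

\begin{definition}\label{def:mixing}
We call this family \emph{mixing} if the following two conditions hold.
\begin{itemize}
\item[(M1)] The sequence $\xi$ is $\psi$-mixing. That is, there are $\psi(r)\in[0,\infty]$ with $\psi(r)\to0$ such that
\[
|\PP(A\cap B)-\PP(A)\PP(B)|\le\psi(r)\PP(A)\PP(B)
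\]
for $A\in\cF_{(-\infty,0]}$ and $B\in\cF_{[r,\infty)}$.
\item[(M2)] There are $C,c>0$ and $\cF_{[-r,r]}$-measurable functions $f_r$ with $\sup|f-f_r|\le Ce^{-cr}$.
\end{itemize}
\end{definition}

Condition (M2) is H\"older continuity in the usual symbolic metric. No rate of decay is required in (M1).

Let $H$ be the Jacobi matrix on $\ell^2(\Z)$ given by
\[
(Hv)(x)=a_xv(x+1)+b_xv(x)+a_{x-1}v(x-1).
\]
We write $H_\Lambda$ for its restriction to $\Lambda\subset\Z$, so that $J=H_{[1,\infty)}$ and $J^{(n)}=H_{[1,n]}$. Let $H^{[r]}$ be the matrix defined with $f_r$ in place of $f$. We fix $\kappa>0$ such that
\begin{equation}\label{eq:approx}
\|H-H^{[r]}\|\le e^{-\kappa r}\qquad\text{for all large }r .
\end{equation}
The transfer matrices and the Lyapunov exponent are
\[
T_{[p,q]}(E)=S_q(E)\cdots S_p(E),\qquad
S_x(E)=\begin{pmatrix}(E-b_x)/a_x&-1/a_x\\ a_x&0\end{pmatrix},
\]
\[
\gamma(E)=\lim_{n\to\infty}\frac1n\E\log\|T_{[1,n]}(E)\|.
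\]
Let $\nu$ be the density of states measure, and let $N(E)=\nu((-\infty,E])$. The function $N$ is continuous. The numbers $N(E_j^{(n)})$ are called the \emph{unfolded} eigenvalues.

\begin{theorem}\label{thm:loc}
For a mixing family the following holds almost surely. The spectral measures of $H$ and of $J$, restricted to $\{\gamma>0\}$, are pure point. Every eigenvector of $H$ or $J$ with eigenvalue in this set decays exponentially.
\end{theorem}

\begin{theorem}\label{thm:poisson}
Consider a mixing family.
\begin{itemize}
\item[(i)] For $\nu$-almost every $E_0$ with $\gamma(E_0)>0$, the point process
\[
\Xi_n=\sum_{j=1}^n\delta_{n\left(N(E_j^{(n)})-N(E_0)\right)}
\]
converges in distribution to the Poisson process on $\R$ of intensity one.
\item[(ii)] For Lebesgue almost every $E_0$ with $\gamma(E_0)>0$ and $\rho(E_0)=N'(E_0)>0$, the process $\sum_j\delta_{n(E_j^{(n)}-E_0)}$ converges in distribution to the Poisson process of intensity $\rho(E_0)$.
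\item[(iii)] If $\gamma>0$ holds $\nu$-almost everywhere, then for every $s>0$
\[
\frac1n\#\left\{j<n:\ n\big(N(E_{j+1}^{(n)})-N(E_j^{(n)})\big)>s\right\}\longrightarrow e^{-s}
\]
in probability.
\end{itemize}
\end{theorem}

\begin{remark}
Part (ii) has the same form as the theorem of \cite{ALS}, with the Poisson process in place of clock behavior. When $\nu$ is singular, (ii) is empty, and the unfolding in (i) supplies the correct scale.
\end{remark}

\begin{remark}
Ergodicity cannot replace (M1). The almost Mathieu operator with large coupling and a sufficiently Liouville frequency has $\gamma>0$ and no eigenvalues \cite{AS}. We do not prove that $\gamma>0$. In the examples of Section 5 this comes from \cite{Fur,ADZ1}. We also make no claim about dynamical localization, or about the exceptional energies in (i).
\end{remark}

We now outline the proofs. At a fixed energy with $\gamma>0$, a long box is a good barrier with high probability. The difficulty is that the relevant energies depend on the coefficients. When the single site distribution has a density, spectral averaging reduces the problem to a fixed energy \cite{SW}. We replace it by revealing the energy a few digits at a time. If there are barriers of length $\ell$ on both sides of the origin, then the spectral measure at resolution $e^{-c\ell}$ is determined by the coefficients up to the barriers. These digits of the energy are therefore almost independent of the coefficients farther out. They are also enough to decide whether the next, longer box is a barrier. The failure probabilities at a fixed energy are summable, by the ergodic theorem and the second Borel--Cantelli lemma. A stopping rule then closes the induction. The notion of a good box is that of multiscale analysis \cite{FS}, and the freedom in the choice of its endpoints is as in \cite{BG}.

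For Theorem \ref{thm:poisson} we cut $[1,n]$ into almost independent blocks, as in \cite{Mol,Min}, and we attach eigenvalues to localization centers, as in \cite{GK}. The main task is to exclude clusters of eigenvalues within one block, which is normally done by a Minami estimate. Two eigenvalues with centers at distance $d$ are almost independent at resolution $e^{-cd}$. The total probability that they agree at this resolution is thus controlled by
\[
\sum_d(\nu\times\nu)\{|E-E'|\le e^{-cd}\}.
\]
This sum is finite for every ergodic family, because $\nu$ has finite logarithmic energy by the Thouless formula. It is the only regularity of $\nu$ that we use.

\section{Estimates at a Fixed Energy}

A \emph{box} is a finite interval $\Lambda\subset\Z$, and $|\Lambda|$ is its cardinality. An \emph{$\ell$-box} is a box of the form $[p,p+\ell]$. Fix $g>0$ and put
\[
\eps=\min(g,\kappa)/100 .
\]
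In the first three lemmas, constants may depend on $g$ and on the family.

\begin{definition}
Let $H'$ be a Jacobi matrix, $z\in\mathbb{C}$ and $\lambda\ge1$. An $\ell$-box is \emph{$(H',z,\lambda)$-good} if, for one of the four boxes $\Lambda'$ obtained by deleting at most one site at each end, $H'_{\Lambda'}-z$ is invertible and
\[
|(H'_{\Lambda'}-z)^{-1}(x,y)|\le\lambda e^{\eps\ell-g|x-y|},\qquad x,y\in\Lambda'.
\]
\end{definition}

\begin{lemma}\label{lem:good}
Let $\ell$ be large.
\begin{itemize}
\item[(i)] Let $\lambda\le2$ and $\|H'-H''\|+|z'-z''|\le3e^{-2\eps\ell}$. Then an $(H',z',\lambda)$-good $\ell$-box is $(H'',z'',2\lambda)$-good.
\item[(ii)] If $[p,p+\ell]$ is $(H,z,4)$-good and $Hv=zv$ on this box, then for $p<x<p+\ell$
\[
|v(x)|\le Ce^{\eps\ell-g\dist(x,\{p,p+\ell\})}\max_{p-1\le y\le p+\ell+1}|v(y)| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $V$ is a tridiagonal matrix on $\Lambda'$, then
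\[
\sum_{x',y'}e^{-g|x-x'|}|V(x',y')|e^{-g|y'-y|}\le3e^g(\ell+1)\|V\|e^{-g|x-y|}.
\]
So in the Neumann series for the perturbed resolvent, each successive entrywise bound gains a factor $C\ell e^{-\eps\ell}\le1/2$. This proves (i). For (ii), let $\Lambda'=[p',q']$ and $G=(H_{\Lambda'}-z)^{-1}$, and use
\[
v(x)=-a_{p'-1}G(x,p')v(p'-1)-a_{q'}G(x,q')v(q'+1). \qedhere
\]
\end{proof}

We work with the scales
\[
\ell_k=2\cdot5^k,\qquad \delta_k=2^{-\lfloor3\eps\ell_k\rfloor},\qquad \eta_k=\delta_{k+1}^2 .
\]
For large $k$,
\begin{equation}\label{eq:scales}
e^{-21\eps\ell_k}\le\eta_k\le\delta_k\le e^{-2\eps\ell_k},\qquad
\|H-H^{[\ell_{k-1}]}\|\le e^{-20\eps\ell_k}.
\end{equation}
Let $\cP_k$ be the partition of $\R$ into the \emph{cells} $t+[i\delta_k,(i+1)\delta_k)$, $i\in\Z$. The shift $t\in[0,1]$ will be chosen in Lemma \ref{lem:local}. These partitions are nested. We write $I_k(E)$ for the cell of $\cP_k$ that contains $E$.

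For $I\in\cP_k$, call an $\ell_k$-box \emph{$I$-good} if it is $(H^{[\ell_{k-1}]},E_I,2)$-good, where $E_I$ is the midpoint of $I$. This event depends only on the $\xi_j$ within distance $\ell_{k-1}$ of the box. By Lemma \ref{lem:good}(i), for large $k$,
\begin{equation}\label{eq:chain}
\begin{split}
&(H,E,1)\text{-good for some }E\in I\ \Longrightarrow\ I\text{-good}\\
&\qquad\Longrightarrow\ (H,z,4)\text{-good whenever }\re z\in I,\ |\im z|\le\delta_k .
\end{split}
\end{equation}
Let $\pi_k(E)$ be the probability that a given $\ell_k$-box is not $I_k(E)$-good. It does not depend on the position of the box, and it is constant on the cells of $\cP_k$.

\begin{lemma}\label{lem:sum}
If $\gamma(E)>g$, then $\sum_k\pi_k(E)<\infty$.
\end{lemma}

\begin{proof}
We first show that almost surely $[\ell,2\ell]$ is $(H,E,1)$-good for all large $\ell$. Write $\gamma=\gamma(E)$. For fixed $m$, cut $[p,q]$ into pieces of $m$ sites in the $m$ possible ways and average. This gives
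\[
\log\|T_{[p,q]}\|\le\frac1m\sum_{j=p}^q\log\|T_{[j,j+m-1]}\|+O(m).
\]
Apply Birkhoff's theorem and then take $m$ large. We find that almost surely
\begin{equation}\label{eq:upper}
\log\|T_{[p,q]}\|\le\gamma(q-p)+o(\ell)\qquad\text{uniformly for }[p,q]\subset[1,2\ell].
\end{equation}
Also, almost surely,
\[
\|T_{[\ell,2\ell]}\|\ge\|T_{[1,2\ell]}\|/\|T_{[1,\ell-1]}\|=e^{\gamma\ell+o(\ell)}.
\]
By \eqref{eq:entries}, one of the four admissible boxes $\Lambda'$ satisfies $|P_{\Lambda'}(E)|\ge e^{\gamma\ell-o(\ell)}$. Then \eqref{eq:cramer} and \eqref{eq:upper} bound the Green's function of $\Lambda'$ by $e^{-\gamma|x-y|+o(\ell)}$, as required.

Let $A_k$ be the event that $[\ell_k,2\ell_k]$ is $I_k(E)$-good. By \eqref{eq:chain}, $\PP(\bigcap_{k\ge k_0}A_k)>0$ for large $k_0$. Now $A_k\in\cF_{[4\ell_{k-1},11\ell_{k-1}]}$, while the earlier events depend only on $\xi_j$ with $j\le3\ell_{k-1}$. So by (M1), for large $k_0$, the conditional probability that $A_k$ fails given $A_{k_0},\dots,A_{k-1}$ is at least $\pi_k(E)/2$. Hence $\prod_{k\ge k_0}(1-\pi_k(E)/2)>0$.
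\end{proof}

The next lemma says that barriers make the spectral measure local. Let $\mu_x$ denote the spectral measure of $H$ and $\delta_x$. Sums over cells are restricted to the finitely many cells that meet $[-3C_0,3C_0]$, an interval containing the spectrum. For an integer $w\ge0$ and $I\in\cP_{k+1}$, let $\cB_k(I)$ be the event that the two boxes
\[
\pm\big(w+[\ell_k,2\ell_k]\big)
\]
are $\widehat I$-good, where $\widehat I\in\cP_k$ is the cell containing $I$.

\begin{lemma}\label{lem:local}
There are $t\in[0,1]$ and a summable sequence $(e_k)$ with the following property. For every $w$ and every large $k$ there are random variables $\widetilde\mu(I)\ge0$, $I\in\cP_{k+1}$, measurable with respect to $\cF_{[-w-3\ell_k,\,w+3\ell_k]}$, such that
\begin{equation}\label{eq:local}
\E\sum_{I\in\cP_{k+1}}|\mu_0(I)-\widetilde\mu(I)|\,\one_{\cB_k(I)}\le e_k .
\end{equation}
The threshold for $k$ does not depend on $w$.
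\end{lemma}

\begin{proof}
Let $G(z)=(H-z)^{-1}$. Let $\widetilde G(z)$ be the resolvent of the restriction $\widetilde H$ of $H^{[\ell_k]}$ to $[-w-2\ell_k,w+2\ell_k]$. Put
\begin{align*}
\mu^\eta(I)&=\frac1\pi\int_I\im G(E+i\eta_k)(0,0)\,dE,\\
\widetilde\mu(I)&=\frac1\pi\int_I\im\widetilde G(E+i\eta_k)(0,0)\,dE .
\end{align*}
Then $\widetilde\mu(I)$ has the stated measurability.

Suppose that $\cB_k(I)$ holds, and let $z=E+i\eta_k$ with $E\in I$. The vector $v=G(z)\delta_0$ has norm at most $\eta_k^{-1}$ and solves $Hv=zv$ on both boxes. By \eqref{eq:chain} and Lemma \ref{lem:good}(ii), $|v|\le Ce^{-49\eps\ell_k}\eta_k^{-1}$ at the midpoints of the two boxes and at their neighbors. Let $v'$ equal $v$ between the two midpoints and vanish elsewhere. By \eqref{eq:approx},
\[
\|(\widetilde H-z)v'-\delta_0\|\le\big(Ce^{-49\eps\ell_k}+e^{-\kappa\ell_k}\big)\eta_k^{-1}.
\]
Applying $\widetilde G(z)$ and using \eqref{eq:scales}, we get
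\[
|G(z)(0,0)-\widetilde G(z)(0,0)|\le Ce^{-49\eps\ell_k}\eta_k^{-2}\le Ce^{-7\eps\ell_k}.
\]
Hence $\sum_I|\mu^\eta(I)-\widetilde\mu(I)|\one_{\cB_k(I)}\le Ce^{-7\eps\ell_k}$.

It remains to compare $\mu^\eta$ with $\mu_0$. The former is the convolution of the latter with the Cauchy distribution of width $\eta_k$. Therefore
\[
\E\sum_I|\mu_0(I)-\mu^\eta(I)|\le2\int\min\Big(1,\frac{\eta_k}{\dist(E,\partial I_{k+1}(E))}\Big)\,d(\E\mu_0)(E).
\]
If $t$ is uniform on $[0,1]$, the distance in this formula is uniform on $[0,\delta_{k+1}/2]$. Since $\min(1,y)\le\sqrt y$, the average of the right hand side over $t$ is at most $6\sqrt{\eta_k/\delta_{k+1}}=6\sqrt{\delta_{k+1}}$. These numbers are summable, so the right hand side is summable in $k$ for almost every $t$. Fix such a $t$.
\end{proof}

We turn to the counting of eigenvalues. For $0<u<1$ let
\[
\Theta(u)=\min\{E:N(E)\ge u\}.
\]
The map $\Theta$ carries Lebesgue measure to $\nu$, the map $N$ carries $\nu$ to Lebesgue measure, and $N(\Theta(u))=u$. Put
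\[
\cU=\{u\in(0,1):\gamma(\Theta(u))>0\}.
\]
For a box $\Lambda$ and $W\subset\R$, let $X_\Lambda(W)$ be the number of eigenvalues $E$ of $H_\Lambda$ with $N(E)\in W$. Thus $\cN_\Lambda(u)=X_\Lambda([0,u))$ is the number of eigenvalues below $\Theta(u)$. Define
\[
D_{l,m}(u)=\cN_{(-l,m]}(u)-\cN_{(-l,0]}(u)-\cN_{(0,m]}(u).
\]
The coupling between the sites $0$ and $1$ has one positive and one negative eigenvalue, so $|D_{l,m}|\le1$.

\begin{lemma}\label{lem:defect}
For almost every $u\in\cU$, the random variables $D_{l,m}(u)$ converge in $L^1(\PP)$ to a limit $D(u)$ as $l,m\to\infty$.
\end{lemma}

\begin{proof}
Let $E=\Theta(u)$. An eigenvalue of the restriction of $H$ to a box or a half line is an atom of the spectral measure at an endpoint. The averages of these measures have only countably many atoms, and $\nu$ has none. So we may assume that, almost surely, $E$ is not an eigenvalue of any such restriction.

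Let $\phi_\pm$ be the solutions that decay at $\pm\infty$ (see (A2) in the appendix). By our assumption on $E$, they almost surely have no zeros. The solution that vanishes at $m+1$ is
\[
v=\phi_+-\frac{\phi_+(m+1)}{\phi_-(m+1)}\,\phi_- .
\]
The coefficient here tends to zero in probability. Indeed, in the notation of (A2), $\|\Phi_+(m+1)\|/\|\Phi_-(m+1)\|\to0$ almost surely, while $\|\Phi_-(m+1)\|/|\phi_-(m+1)|$ is finite and has a distribution independent of $m$. It follows that, in probability,
\[
G_+:=(H_{(0,m]}-E)^{-1}(1,1)=-\frac{v(1)}{a_0v(0)}\longrightarrow-\frac{\phi_+(1)}{a_0\phi_+(0)} .
\]
In the same way,
\[
G_-:=(H_{(-l,0]}-E)^{-1}(0,0)\longrightarrow-\frac{\phi_-(0)}{a_0\phi_-(1)} .
\]
Take Schur complements with respect to the sites other than $0$ and $1$. By additivity of inertia,
\[
D_{l,m}(u)=\operatorname{neg}\begin{pmatrix}1/G_-&a_0\\a_0&1/G_+\end{pmatrix}
-\operatorname{neg}\begin{pmatrix}1/G_-&0\\0&1/G_+\end{pmatrix},
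\]
where $\operatorname{neg}$ counts negative eigenvalues. Both matrices converge in probability, and both limits are invertible. For the first one, this is because the Wronskian of $\phi_+$ and $\phi_-$ is nonzero. So $D_{l,m}(u)$ converges in probability, and it is bounded.
\end{proof}

\begin{lemma}\label{lem:count}
Almost every $u_0\in\cU$ has the following properties. Let $B$ be a finite union of bounded intervals, and put $W_n=u_0+B/n$. Let $\Lambda_n,\Lambda_n'$ be adjacent boxes whose cardinalities tend to infinity and are at most $n$. Then:
\begin{itemize}
\item[(a)] $\E X_{\Lambda_n}(W_n)=|\Lambda_n||B|/n+o(1)$.
\item[(b)] $\E\,|X_{\Lambda_n\cup\Lambda_n'}(W_n)-X_{\Lambda_n}(W_n)-X_{\Lambda_n'}(W_n)|\to0$.
\item[(c)] For all $A,\theta>0$ we have $n|N(E)-N(E')|\to0$, uniformly over pairs with $|N(E)-u_0|\le A/n$ and $|E-E'|\le e^{-\theta n}$.
\end{itemize}
\end{lemma}

\begin{proof}
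The sequence $\nu([E-e^{-d},E+e^{-d}])$, $d\ge1$, is nonincreasing, and it is summable by \eqref{eq:energy}. So it is $o(1/d)$ for every $E$. By Egorov's theorem, $\cU$ is exhausted up to a null set by countably many sets $\cK$ on which both this estimate at $E=\Theta(u)$ and the convergence in Lemma \ref{lem:defect} are uniform. Let $u_0\in\cK$ be a density point of $\cK$. We may also assume that $\Theta$ is continuous at $u_0$, and that $\Theta(u_0)$ is almost surely not an eigenvalue of any box.

For fixed $k$, the map $u\mapsto D_{k,k}(u)\in L^1(\PP)$ is then continuous at $u_0$. Together with the uniform convergence on $\cK$, this gives
\begin{equation}\label{eq:Dlimit}
\|D_{l,m}(u)-D(u_0)\|_{L^1}\to0\qquad\text{as }l,m\to\infty,\ u\to u_0,\ u\in\cK .
\end{equation}
By stationarity, $\E\cN_{[1,2l]}=2\E\cN_{[1,l]}+\E D_{l,l}$. Since $\E\cN_{[1,l]}(u)/l\to u$, iteration yields
\[
\E\cN_{[1,l]}(u)-lu=-\sum_{j\ge0}2^{-j-1}\,\E D_{2^jl,2^jl}(u).
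\]
In the limit \eqref{eq:Dlimit}, the right hand side tends to $-\E D(u_0)$.

Taking differences at two values of $u$, we obtain (a) and (b) with $W_n$ replaced by any sequence of intervals $[u_n,u_n')$ whose endpoints lie in $\cK$ and tend to $u_0$. In (a), $|B|/n$ is then replaced by $u_n'-u_n$. Because $u_0$ is a density point, every interval making up $W_n$ can be approximated from inside and outside by such intervals, with an error $o(1/n)$ in length. The counts change by $o(1)$ in mean, and (a) and (b) follow.

For (c), fix $\sigma>0$ and suppose that $|N(E)-N(E')|\ge\sigma/n$. For large $n$ there is $u\in\cK$ strictly between $N(E)$ and $N(E')$. Then $\Theta(u)$ lies between $E$ and $E'$, so that
\[
\sigma/n\le\nu\big([\Theta(u)-e^{-\theta n},\Theta(u)+e^{-\theta n}]\big)=o(1/n).
\]
This is impossible for large $n$.
\end{proof}

\section{Proof of Theorems \ref{thm:loc} and \ref{thm:poisson}}

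\begin{proof}[Proof of Theorem \ref{thm:loc}]
We begin with $H$. Fix $g>0$ and choose $t$ as in Lemma \ref{lem:local}. Let $\bar\mu=\E\mu_0$, and let $\Q$ be the probability measure $\PP(d\xi)\mu_0(dE)$ on pairs $(\xi,E)$.

Given $w$, the \emph{boxes of level $k$} are the $22$ boxes
\[
\pm\big(w+[j5^k,(j+2)5^k]\big),\qquad j=2,\dots,12 .
\]
They are $\ell_k$-boxes, and those with $j=2$ are the two used in $\cB_k$. Say that $(\xi,E)$ \emph{passes level $k$} if all of them are $I_k(E)$-good. We claim that
\begin{equation}\label{eq:claim}
\parbox{0.8\textwidth}{for $\Q$-almost every $(\xi,E)$ with $\gamma(E)>g$, there are $w$ and $k_0$ such that $(\xi,E)$ passes every level $k\ge k_0$.}
\end{equation}

Fix $\sigma>0$ and a large $k_0$. For $k\ge k_0$ let $h_k$ be the indicator function of the set $\{\sum_{j=k_0}^k\pi_j\le\sigma\}$. It is deterministic and constant on the cells of $\cP_k$, and
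\begin{equation}\label{eq:stop}
\sum_{k\ge k_0}h_k(E)\pi_k(E)\le\sigma\qquad\text{for every }E .
\end{equation}

Let $\Lambda$ be a box of level $k_0$, and let $F_\Lambda(I)$ be the event that $\Lambda$ is not $I$-good. Each $\mu_0(I)$ can be approximated in $L^1$ by functions of finitely many $\xi_j$. So by (M1), $\E[\mu_0(I)\one_{F_\Lambda(I)}]\to\bar\mu(I)\pi_{k_0}(I)$ as $w\to\infty$. There are finitely many cells, and we fix $w$ so large that, for all $22$ boxes,
\begin{equation}\label{eq:start}
\Q\big(h_{k_0}(E)=1,\ F_\Lambda(I_{k_0}(E))\big)\le\int h_{k_0}\pi_{k_0}\,d\bar\mu+\sigma .
\end{equation}

Next let $k\ge k_0$, let $\Lambda$ be a box of level $k+1$, and let $I\in\cP_{k+1}$. The variable $\widetilde\mu(I)\one_{\cB_k(I)}$ depends only on $\xi_j$ with $|j|\le w+3\ell_k$. The event $F_\Lambda(I)$ depends only on $\xi_j$ with $j\ge w+4\ell_k$, or only on those with $j\le-w-4\ell_k$. We may assume that $\psi(\ell_k)\le1$. Using \eqref{eq:local}, then (M1), and then \eqref{eq:local} again, we get
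\begin{equation}\label{eq:step}
\begin{split}
&\Q\big(h_{k+1}(E)=1,\ (\xi,E)\text{ passes level }k,\ F_\Lambda(I_{k+1}(E))\big)\\
&\qquad\le\sum_Ih_{k+1}(I)\,\E\big[\widetilde\mu(I)\one_{\cB_k(I)}\one_{F_\Lambda(I)}\big]+e_k\\
&\qquad\le2\sum_Ih_{k+1}(I)\pi_{k+1}(I)\,\E\big[\widetilde\mu(I)\one_{\cB_k(I)}\big]+e_k\\
&\qquad\le2\int h_{k+1}\pi_{k+1}\,d\bar\mu+3e_k .
\end{split}
\end{equation}

On the set $Z=\{E:\sum_{j\ge k_0}\pi_j(E)\le\sigma\}$, all the $h_k$ equal one. Decompose according to the first level that is not passed. By \eqref{eq:stop}--\eqref{eq:step},
\[
\Q\big(E\in Z,\ \text{some level }k\ge k_0\text{ is not passed}\big)\le66\sigma+66\sum_{k\ge k_0}e_k .
\]
By Lemma \ref{lem:sum}, $\bar\mu(\{\gamma>g\}\setminus Z)\to0$ as $k_0\to\infty$. The set where \eqref{eq:claim} fails therefore has $\Q$-measure at most $66\sigma$. Since $\sigma$ is arbitrary, the claim follows.

Suppose that $(\xi,E)$ passes all large levels, and let $v$ be a polynomially bounded solution of $Hv=Ev$. The middle halves of the boxes of level $k$ cover $\pm(w+[2.5\cdot5^k,13.5\cdot5^k])$. Thus every $x$ with $|x|$ large lies in the middle half of a box of some large level $k$, with $|x|\le w+7\ell_k$. By \eqref{eq:chain} and Lemma \ref{lem:good}(ii),
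\[
|v(x)|\le C(w+\ell_k)^Ce^{\eps\ell_k-g\ell_k/4}\le C'e^{-g|x|/30}.
\]
Now use Shnol's theorem (A3), and let $g\to0$ along a sequence. We find that, almost surely, $\mu_0$-almost every $E$ with $\gamma(E)>0$ is an eigenvalue with an exponentially decaying eigenvector. By stationarity the same holds for every $\mu_x$. The eigenvalues form a countable set, each is simple, and each is an atom of some $\mu_x$. This proves the theorem for $H$.

For $J$, repeat Lemma \ref{lem:local} and the argument above with $\mu_0$ replaced by the spectral measure of $J$ and $\delta_1$. Use only the boxes to the right of the origin, and restrict $H^{[\ell_k]}$ to $[1,w+2\ell_k]$ in the definition of $\widetilde H$. We used no property of $\bar\mu$ other than its being a probability measure on $[-3C_0,3C_0]$, so nothing else changes.
\end{proof}

The following lemma takes the place of the Minami estimate. It says that a short block rarely contributes more than one eigenvalue to a microscopic window.

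\begin{lemma}\label{lem:simple}
For almost every $u_0\in\cU$ the following holds. Let $B$ be a finite union of bounded intervals, let $W_n=u_0+B/n$, and put
\[
q_n(\alpha)=\PP\big(X_{[1,\alpha n]}(W_n)\ge1\big),\qquad0<\alpha<1 .
\]
Then
\[
\lim_{\alpha\to0}\limsup_{n\to\infty}\big|\alpha^{-1}q_n(\alpha)-|B|\big|=0 .
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:count}(a) gives $\limsup_nq_n(\alpha)\le\alpha|B|$. For the lower bound fix positive integers $M$ and $A$, with $B\subset[-A,A]$. Constants below may depend on $M$ and $A$.

\smallskip
\emph{Step 1: states.} A \emph{state} is a pair $(x,E)$ such that $E$ is an eigenvalue of $H$, the leftmost maximum of the modulus of its normalized eigenvector $\varphi$ is at $x$, and
\[
|\varphi(y)|\le Me^{-|y-x|/M}\qquad\text{for all }y .
\]
Eigenpairs can be enumerated measurably \cite{GKe}. There is $R=R(M)$ such that $\|\one_{[x-R,x+R]}\varphi\|\ge0.95$ for every state. So $|\varphi(x)|$ is bounded below, and by Bessel's inequality there are at most $C$ states at each site.

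For a Borel set $F$, stationarity gives
\begin{align*}
\E\,\#\{\text{states }(0,E):E\in F\}
&=\E\sum_{(0,E),\,E\in F}\ \sum_y|\varphi(y)|^2\\
&=\E\sum_{(x,E),\,E\in F}|\varphi(0)|^2\le\nu(F).
\end{align*}
If $F\subset\{\gamma>0\}$, then by Theorem \ref{thm:loc} this quantity increases to $\nu(F)$ as $M\to\infty$. Hence the unfolded energies $N(E)$ of the states at a given site have an intensity $f_M(u)\,du$, where $f_M\le1$ and $f_M\uparrow1$ almost everywhere on $\cU$.

\smallskip
\emph{Step 2: pairs of states.} Let $\theta=\min(1/M,\kappa)/10$. For an integer $d$, partition $\R$ into intervals $\Delta_i$ of length $e^{-\theta d}$, with midpoints $c_i$. Put
\[
\Delta_i^*=[c_i-10e^{-\theta d},\,c_i+10e^{-\theta d}],\qquad\nu_i=\nu(\Delta_i^*).
\]
Each point lies in at most $21$ of the $\Delta_i^*$. We claim that, for all large $d$,
\begin{equation}\label{eq:pair}
\PP\big(\text{there are states }(0,E),(d,E')\text{ with }E\in\Delta_i,\ E'\in\Delta_j\big)\le C\nu_i\nu_j .
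\end{equation}

Let $r=\lfloor d/8\rfloor$. Let $\mathcal A_i$ be the event that there is a unit vector $v$, supported in $[-r,r]$, such that
\[
\|(H^{[r]}-c_i)v\|\le e^{-\theta d},\qquad\|\one_{[-R,R]}v\|\ge0.95 .
\]
This event belongs to $\cF_{[-2r-1,2r+1]}$. If $(0,E)$ is a state with $E\in\Delta_i$, let $v$ be the normalized restriction of $\varphi$ to $[-r,r]$. Then
\[
\|(H^{[r]}-c_i)v\|\le\tfrac12e^{-\theta d}+Ce^{-r/M}+e^{-\kappa r},
\]
so $\mathcal A_i$ occurs when $d$ is large.

On $\mathcal A_i$ we have $\|(H-c_i)v\|\le2e^{-\theta d}$. The spectral projection $\Pi$ of $H$ onto $\Delta_i^*$ therefore satisfies $\|v-\Pi v\|\le0.2$, and so $\|\one_{[-R,R]}\Pi v\|\ge0.75$. It follows that
\[
\sum_{|y|\le R}\mu_y(\Delta_i^*)=\|\one_{[-R,R]}\Pi\|_{\mathrm{HS}}^2\ge\tfrac12 .
\]
By Markov's inequality, $\PP(\mathcal A_i)\le2(2R+1)\nu_i$. Finally, $\mathcal A_i$ and the shift of $\mathcal A_j$ by $d$ depend on sets of coordinates at distance at least $d/2-2$. So (M1) gives \eqref{eq:pair}.

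\smallskip
\emph{Step 3: exceptional states.} Let $d_0$ be large and $\sigma>0$. Call a state $(x,E)$ \emph{exceptional} if there is another state $(x',E')$, at distance $d=|x-x'|$, such that one of the following holds:
\begin{itemize}
\item[(1)] $d\le d_0$ and $|E-E'|\le\sigma$;
\item[(2)] $d>d_0$ and $|N(E)-N(E')|\le2A\max(\nu_i,\nu_j)$, where $\Delta_i\ni E$ and $\Delta_j\ni E'$ belong to the partition associated with $d$.
\end{itemize}
This notion does not involve $n$ or $u_0$.

To estimate (2), fix $d$ and $i$. Consider the indices $j$ with $\nu_j\le\nu_i$ for which the inequality in (2) holds for some $E\in\Delta_i$ and $E'\in\Delta_j$. For such $j$, the set $N(\Delta_j^*)$ lies within distance $(2A+2)\nu_i$ of $N(c_i)$. So the sum of these $\nu_j$ is at most $21(4A+4)\nu_i$. By \eqref{eq:pair} and symmetry in $i,j$, the expected number of states at $0$ that satisfy (2) is at most
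\[
C\sum_{d>d_0}\sum_i\nu_i^2\le C\sum_{d>d_0}(\nu\times\nu)\big\{|E-E'|\le20e^{-\theta d}\big\}.
\]
By \eqref{eq:energy}, this tends to zero as $d_0\to\infty$.

Eigenvalues of $H$ are simple, so different states have different energies. For fixed $d_0$, dominated convergence shows that the expected number of states at $0$ that satisfy (1) tends to zero as $\sigma\to0$.

Choose a sequence of pairs $(d_0,\sigma)$, indexed by $k$, along which the expected number of exceptional states at $0$ is summable. For the $k$th pair, let $g_k(u)\,du$ be the intensity of their unfolded energies. Then $g_k\to0$ almost everywhere.

\smallskip
\emph{Step 4: conclusion.} Let $u_0\in\cU$ satisfy Lemma \ref{lem:count} and be a continuity point of $\Theta$. Assume also that, for all $M$, $A$ and $k$, it is a Lebesgue point of $f_M$ and $g_k$, and that $f_M(u_0)\to1$ and $g_k(u_0)\to0$. This excludes only a null set. Fix $k$, and put $V_n=u_0+[-A,A]/n$. Call two different states \emph{partners} if their unfolded energies lie in $V_n$ and their sites are at distance at most $\alpha n$.

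Suppose that a state $(x,E)$ is not exceptional and has a partner $(x',E')$. For large $n$ we have $|E-E'|\le\sigma$, by continuity of $\Theta$ at $u_0$. So $d=|x-x'|>d_0$. Since (2) fails and $|N(E)-N(E')|\le2A/n$, we get $\max(\nu_i,\nu_j)<1/n$.

The indices $i$ with $\nu_i<1/n$ and $N(\Delta_i)\cap V_n\ne\emptyset$ satisfy $\sum\nu_i\le21(2A+2)/n$. Sum \eqref{eq:pair} over such $i,j$ and over $d_0<d\le\alpha n$. We find that the expected number of nonexceptional states at a given site that have a partner is at most $C\alpha/n$, with $C$ independent of $\alpha$, $k$ and $n$.

Let $B'$ be a finite union of closed intervals in the interior of $B$. Consider the states $(x,E)$ that have no partner and satisfy
\[
\alpha^2n\le x\le(\alpha-\alpha^2)n,\qquad N(E)\in u_0+B'/n .
\]
There is at most one, since any two would be partners. If there is one, then truncating its eigenvector shows that $H_{[1,\alpha n]}$ has an eigenvalue within $Ce^{-\alpha^2n/M}$ of $E$. By Lemma \ref{lem:count}(c), $X_{[1,\alpha n]}(W_n)\ge1$ when $n$ is large. So $q_n(\alpha)$ is at least the expected number of these states, and for small $\alpha$
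\[
\liminf_{n\to\infty}q_n(\alpha)\ge(\alpha-2\alpha^2)\Big(\big(f_M(u_0)-g_k(u_0)\big)|B'|-C\alpha\Big).
\]
Divide by $\alpha$ and let $\alpha\to0$. Then let $k\to\infty$, $M\to\infty$ and $|B'|\to|B|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
For $\nu$-almost every $E_0$ with $\gamma(E_0)>0$, the point $u_0=N(E_0)$ satisfies Lemmas \ref{lem:count} and \ref{lem:simple}. With $W_n=u_0+B/n$ we have $\Xi_n(B)=X_{[1,n]}(W_n)$, and $\E\Xi_n(B)\to|B|$ by Lemma \ref{lem:count}(a). By Kallenberg's criterion (A4), part (i) will follow from
\begin{equation}\label{eq:void}
\PP\big(X_{[1,n]}(W_n)=0\big)\to e^{-|B|}.
\end{equation}

Fix $L\ge2$ and put $\alpha=(1-1/L)/L$. Divide $[1,n]$ into blocks $\Lambda_1,\dots,\Lambda_L$ of $\lfloor\alpha n\rfloor$ sites, each followed by a gap of $n/L^2+O(L)$ sites. By Lemma \ref{lem:count}(b), with probability $1-o(1)$ the count $X_{[1,n]}(W_n)$ is the sum of the counts of the blocks and the gaps. By Lemma \ref{lem:count}(a), the gaps contribute with probability at most $|B|/L+o(1)$.

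Now replace each $H_{\Lambda_j}$ by $H^{[r]}_{\Lambda_j}$, where $r=\lfloor n/4L^2\rfloor$. The eigenvalues move by at most $e^{-\kappa r}$. By Lemma \ref{lem:count}(c), a count can change only if $H_{\Lambda_j}$ has an unfolded eigenvalue within $o(1/n)$ of $\partial W_n$. By Lemma \ref{lem:count}(a), this has probability $o(1)$. The new matrices depend on sets of coordinates whose mutual distances tend to infinity, so by (M1) they are asymptotically independent. Therefore
\begin{equation}\label{eq:blocks}
\limsup_{n\to\infty}\Big|\PP\big(X_{[1,n]}(W_n)=0\big)-(1-q_n(\alpha))^L\Big|\le|B|/L .
\end{equation}
Let $L\to\infty$ and use Lemma \ref{lem:simple}. This proves \eqref{eq:void}, and hence (i).

For (ii), note that a $\nu$-null subset of $\{N'>0\}$ has Lebesgue measure zero. If $N'(E_0)=\rho(E_0)\in(0,\infty)$, the monotone functions $s\mapsto n(N(E_0+s/n)-N(E_0))$ converge to $\rho(E_0)s$ locally uniformly. So (ii) follows from (i).

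For (iii), fix $s>0$ and put
\[
Y_n(u)=\one\big\{X_{[1,n]}([u,u+s/n])=0\big\},\qquad\Psi_n(s)=\int_0^1Y_n(u)\,du .
\]
Now $\cU$ has full measure, so $\E\Psi_n(s)\to e^{-s}$ by \eqref{eq:void}. To compute the second moment, apply the proof of \eqref{eq:blocks} to the union of the windows at $u$ and at $u'$. For almost every pair $(u,u')$ it gives
\[
\limsup_{n\to\infty}\Big|\E Y_n(u)Y_n(u')-\big(1-q_n^u-q_n^{u'}+q_n^{u,u'}\big)^L\Big|\le2s/L .
\]
Here $q_n^u$ is the probability that $H_{\Lambda_1}$ has an unfolded eigenvalue in $[u,u+s/n]$, and $q_n^{u,u'}$ is the probability that this happens for both $u$ and $u'$.

For each realization, the set of $u$ for which it happens has measure at most $\alpha s$. Thus $\iint q_n^{u,u'}\,du\,du'\le\alpha^2s^2$. Deleting $q_n^{u,u'}$ therefore changes the integral of the $L$th power by at most $L\alpha^2s^2\le s^2/L$. Let $n\to\infty$ and then $L\to\infty$. By Lemma \ref{lem:simple} and dominated convergence, $\E\Psi_n(s)^2\to e^{-2s}$. So $\Psi_n(s)\to e^{-s}$ in probability.

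Let $s_j=n\big(N(E_{j+1}^{(n)})-N(E_j^{(n)})\big)$. Then $\Psi_n(s)$ differs from
\[
\frac1n\sum_{j<n}(s_j-s)_+
\]
by at most $N(E_1^{(n)})+1-N(E_n^{(n)})$, which tends to zero by (A1). These convex functions of $s$ therefore converge in probability to $e^{-s}$ at each $s>0$. Their right derivatives are $-\frac1n\#\{j:s_j>s\}$, and by convexity they converge in probability to $-e^{-s}$.
\end{proof}

\section{Examples}

We take $a_n\equiv1$ in this section.

\begin{corollary}\label{cor:examples}
Let $(b_n)$ be one of the following sequences.
\begin{itemize}
\item[(i)] Independent, identically distributed, bounded and nonconstant random variables.
\item[(ii)] $b_n=F(2^n\omega)$, where $\omega$ is uniform on $\R/\Z$.
\item[(iii)] $b_n=F(\mathsf A^n\omega)$, where $\omega$ is uniform on $\R^2/\Z^2$ and $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.
\item[(iv)] $b_n=F(\tau^n\xi)$, where $\xi$ is distributed according to the equilibrium state of a H\"older function on a topologically mixing subshift of finite type with a fixed point.
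\end{itemize}
In (ii)--(iv), $F$ is any nonconstant, real valued, H\"older continuous function. Then $J$ almost surely has pure point spectrum. The unfolded eigenvalues converge to the Poisson process at $\nu$-almost every energy, and their spacings obey the exponential law of Theorem \ref{thm:poisson}(iii).
\end{corollary}

\begin{proof}
In case (i), (M1) and (M2) are immediate, and $\gamma>0$ everywhere by Furstenberg's theorem \cite{Fur}.

In case (iv), (M2) follows from the H\"older continuity of $F$, and (M1) is a standard property of equilibrium states \cite{Bowen}. Avila, Damanik and Zhang \cite{ADZ1} proved that the set $\{\gamma=0\}$ is discrete for every nonconstant H\"older $F$ on a subshift of finite type with a fixed point, provided that the measure is ergodic, is fully supported and has a local product structure. Their result covers these equilibrium states. A discrete set is countable, so it is $\nu$-null and carries no continuous spectrum. Theorems \ref{thm:loc} and \ref{thm:poisson} now apply.

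Case (ii) reduces to (iv). Let $\xi$ be a two sided sequence of fair coin tosses and let $\omega=\sum_{j\ge1}\xi_j2^{-j}$. The matrix $J$ depends only on $\omega$.

Case (iii) reduces to (iv) through the Markov coding of the cat map \cite{AW}. The coding map is H\"older continuous and onto, the subshift is mixing and has a fixed point, and Lebesgue measure corresponds to the measure of maximal entropy.
\end{proof}

In case (i) pure point spectrum is due to Carmona, Klein and Martinelli \cite{CKM}, and the point of the corollary is the statement about eigenvalue statistics. It includes $\PP(b_n=\pm\lambda)=1/2$ for every $\lambda\ne0$. In case (ii) one may take
\[
b_n=\lambda\cos(2\pi2^n\omega)
\]
with any $\lambda\ne0$.

\section{Appendix: Standard facts}

The facts (A1)--(A3) hold for every ergodic family of Jacobi matrices with $a_n$, $1/a_n$ and $b_n$ bounded. See \cite{CL,Teschl}.

\smallskip
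(A1) \emph{Density of states.} Almost surely, $\frac1n\sum_j\delta_{E_j^{(n)}}$ converges weakly to $\nu$, and $\nu=\E\mu_x$ for every $x$. The Thouless formula states that
\[
\gamma(E)=\int\log|E-E'|\,d\nu(E')-\E\log a_0 .
\]
As observed by Craig and Simon \cite{CrS}, the inequality $\gamma\ge0$ then bounds $\int\log^+(1/|E-E'|)\,d\nu(E')$ uniformly in $E$. In particular, $\nu$ has no atoms. For a given $E'$, the number of integers $d\ge1$ with $|E-E'|\le20e^{-\theta d}$ is at most $\theta^{-1}\log^+(20/|E-E'|)$. So for every $\theta>0$,
\begin{equation}\label{eq:energy}
\sup_{E\in\R}\ \sum_{d\ge1}\nu\big([E-20e^{-\theta d},\,E+20e^{-\theta d}]\big)<\infty .
\end{equation}

\smallskip
(A2) \emph{Growth of solutions.} For each fixed $E$, almost surely $\frac1n\log\|T_{[1,n]}(E)\|\to\gamma(E)$. If $\gamma(E)>0$, then by the Oseledets theorem there are almost surely two linearly independent solutions $\phi_\pm$ of $H\phi=E\phi$ such that $\Phi_\pm(x)=(\phi_\pm(x),a_{x-1}\phi_\pm(x-1))$ satisfies
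\[
\lim_{|x|\to\infty}\frac1x\log\|\Phi_\pm(x)\|=\mp\gamma(E).
\]
They are unique up to scalar multiples, so the directions of $\Phi_\pm(x)$ form stationary sequences.

\smallskip
(A3) \emph{Spectral facts.} Shnol's theorem states that, for almost every $E$ with respect to any spectral measure of $H$, the equation $Hv=Ev$ has a nonzero polynomially bounded solution. The same holds for $J$. All eigenvalues of $H$ and $J$ are simple, by constancy of the Wronskian.

Put $P_{[p,q]}(E)=\det(E-H_{[p,q]})/(a_p\cdots a_q)$, with the value $1$ for the empty box. For $q>p$,
\begin{equation}\label{eq:entries}
T_{[p,q]}=\begin{pmatrix}P_{[p,q]}&-P_{[p+1,q]}/a_p\\ a_qP_{[p,q-1]}&-a_qP_{[p+1,q-1]}/a_p\end{pmatrix}.
\end{equation}
By Cramer's rule, for $p\le x\le y\le q$,
\begin{equation}\label{eq:cramer}
|(H_{[p,q]}-E)^{-1}(x,y)|=\frac{|P_{[p,x-1]}|\,|P_{[y+1,q]}|}{a_y\,|P_{[p,q]}|}.
\end{equation}

\smallskip
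(A4) \emph{Kallenberg's criterion} \cite{Kal}. Let $\Xi_n$ be point processes on $\R$. Suppose that $\E\Xi_n(B)\to|B|$ and $\PP(\Xi_n(B)=0)\to e^{-|B|}$ for every finite union $B$ of bounded intervals. Then $\Xi_n$ converges in distribution, in the vague topology, to the Poisson process of intensity one.

\end{document}
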